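\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\S{{\mathcal S}}
\def\O{{\mathcal O}}
\def\P{{\mathcal P}}
\def\U{{\mathcal U}}
\def\g{{\mathfrak g}}
\def\m{{\mathfrak m}}
\def\ep{\varepsilon}
\def\wh{\widehat}
\def\ol{\overline}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Spectral synthesis and division on nilpotent Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnote{keywords: nilpotent Lie group, Schwartz algebra, closed ideal, jet, spectral synthesis, division of distributions -- 2020 Mathematics Subject Classification: 22E30, 22E27, 43A45, 46F10}
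We prove Whitney's spectral theorem for the Schwartz convolution algebra $\S(G)$ of an arbitrary connected, simply connected nilpotent Lie group $G$: every closed two-sided ideal is determined by its jets at the points of $\wh G$. Equivalently, every closed bi-invariant space of tempered distributions is spanned by the finite sums of polynomials times matrix coefficients which it contains. For left ideals the theorem fails. We then show that every two-sided ideal of the enveloping algebra generates a closed ideal of $\S(G)$. In particular, every non-zero bi-invariant differential operator maps $\S'(G)$ onto itself.
\end{abstract}

\section{Introduction}

The ideal theory of the algebra $\S(\R^n)$ rests on two theorems. H. Whitney \cite{Wh} showed that a function belongs to a closed ideal as soon as it does so in the sense of Taylor expansions at each point. L. H\"ormander \cite{Hor}, S. \L ojasiewicz \cite{Loj} and B. Malgrange \cite{Ma} showed that ideals generated by polynomials are closed, and thereby solved the problem of the division of distributions.

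Let $G=\exp\g$ be a connected, simply connected nilpotent Lie group. The corresponding algebra is then the convolution algebra $\S(G)$, and the points are the irreducible unitary representations of $G$. This algebra is also the main tool in the ideal theory of $L^1(G)$. R. Howe \cite{Ho} determined its image under one irreducible representation. Y.-F. Lin, J. Ludwig and C. Molitor-Braun \cite{LLM} extended his result to small open pieces of invariant sub-manifolds of $\g^*$, in order to identify the prime ideals attached to locally closed orbits of a group of automorphisms.

In this paper we establish both classical theorems for every such group $G$. The spectral theorem says that each closed two-sided ideal of $\S(G)$ is determined by its jets at the points of $\wh G$, and so is an intersection of ideals whose hull is one point. Nothing is assumed about the hull of the ideal. It may be any closed set, and it may meet any number of the layers into which $\g^*$ is usually divided. For the Schwartz functions in a closed ideal of $L^1(G)$, jets of one fixed order suffice.

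Whitney's proof uses fine partitions of unity, which are not available on the non-Hausdorff space $\wh G$. We replace them by convex combinations of matrix coefficients, truncated to a large ball. The right combination is found by minimising a Hilbert space norm. This costs a fixed power of the radius of the ball, and jets of high order gain more than that power. Baire's theorem takes the place of Whitney's stratification by rank. The proof uses no parametrisation of co-adjoint orbits.

The division theorem says that $P*\S(G)$ is closed for every two-sided ideal $P$ of the enveloping algebra. By the spectral theorem, membership in $P*\S(G)$ can then be tested point by point. Dually, the system of differential equations defined by $P$ is solvable in $\S'(G)$ whenever the formal compatibility conditions hold.

To our knowledge, the earlier results of this kind for general nilpotent groups concern one point of $\wh G$, or minimal ideals. J. Ludwig \cite{Lu} constructed the minimal ideal with a given hull, using the functional calculus of J. Dixmier \cite{Di1}. F. du Cloux \cite{dC} studied the jets at a point $\pi\in\wh G$. It is also due to him that $\ker\pi\cap\S(G)=\ker(d\pi)*\S(G)$, which gives the closedness of $P*\S(G)$ for primitive $P$. The ideals with hull $\{\pi\}$ were described by means of spaces of polynomials in \cite{LMP}, for flat orbits and weighted algebras, and by I. Belti\c t\u a and J. Ludwig \cite{BL}, for all orbits and $L^1(G)$. Our jets are defined as in \cite{BL}. As for division, M. Ra\"is \cite{Ra} proved that a non-zero bi-invariant operator $D$ has a tempered fundamental solution. We solve $DT=T_1$ in $\S'(G)$ for every tempered $T_1$.

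Section \ref{gen} fixes the notation and collects what we need of the functional calculus. The spectral theorem is stated in Section \ref{main}. It is proved in Section \ref{proof}, which ends with a counterexample for left ideals. Section \ref{div} is devoted to division.

\section{Notations and generalities}\label{gen}

\subsection{The Schwartz algebra}

We identify $G$ with $\g$, choose a Euclidean norm $\|x\|$ on $\g$ and write $\S=\S(G)$. Convolution is denoted by juxtaposition, its unit by $1$, and pointwise multiplication by a dot. Let $w(x)$ be $1$ plus the distance from $x$ to the identity for a left-invariant Riemannian metric. Then
\[
w(x^{-1})=w(x),\qquad w(xy)\le w(x)w(y),\qquad |w(yx)-w(x)|\le w(y),
\]
and each of $w(x)$ and $1+\|x\|$ is bounded by a polynomial in the other. For $m\in\N$ put
\[
|f|_m=\|w^m\cdot f\|_{L^1},\qquad \|f\|_m=\|w^m\cdot f\|_{L^2},\qquad H_m=\{f;\ \|f\|_m<\infty\}.
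\]
We have $|af|_m\le|a|_m|f|_m$ and $\|af\|_m\le|a|_m\|f\|_m$. The topology of $\S$ is defined by the semi-norms $\sup w^m|Df|$, where $D$ runs through the right-invariant differential operators, or through the left-invariant ones. By the Cauchy--Schwarz inequality, $af$ and $fa$ lie in $\S$ if $a\in\S$ and $f\in\bigcap_mH_m$. For the same reason, for each continuous semi-norm $q$ on $\S$ there is an $m$ such that
\begin{equation}\label{reg}
q(af)+q(fa)\le C_a\|f\|_m\qquad(a,f\in\S).
\end{equation}
A closed subspace of $\S$ is a left (right) ideal if and only if it is invariant under left (right) translations.

We use the following standard facts (see \cite{CG,Di2}). The regular representation of $C^*(G)$ is faithful. Every $\pi\in\wh G$ maps $C^*(G)$ to compact operators, so the points of $\wh G$ are closed. Every closed subset of $\wh G$ is the spectrum of a $C^*$-algebra, and hence a Baire space. The \emph{hull} of $A\subset\S$ is the closed set $h(A)=\{\pi\in\wh G;\ \pi(A)=0\}$.

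\subsection{Jets}

Let $s$ be the step of $\g$. Choose coordinates $x_1,\dots,x_n$ adapted to the lower central series, and give $x_i$ its usual weight $d_i\in\{1,\dots,s\}$. The $i$-th coordinate of $xy$ is a polynomial in $(x,y)$ of weighted degree at most $d_i$. The space $\P_M$ of polynomials of weighted degree at most $M$ is therefore invariant under left and right translations. The representation $\tau_M$ of $G$ on $\P_M$ by right translations is unipotent, and its coefficients span $\P_M$.

\begin{definition}
For $\pi\in\wh G$, the \emph{$M$-jet} of $f\in\S$ at $\pi$ is the operator
\[
\pi_M(f)=\int_G f(x)\,\pi(x)\otimes\tau_M(x)\,dx .
\]
The kernel of the homomorphism $\pi_M$ is the closed two-sided ideal
\[
\m_M(\pi)=\{f\in\S;\ \pi(p\cdot f)=0\text{ for all }p\in\P_M\}.
\]
A \emph{generalised coefficient} of $\pi$, of order at most $M$, is a finite sum of functions $p(x)\langle\pi(x)\xi,\eta\rangle$, where $p\in\P_M$ and $\xi,\eta$ are smooth vectors. We regard it as a tempered distribution. It annihilates $\m_M(\pi)$.
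\end{definition}

In a suitable basis of $\P_M$, the jet $\pi_M(f)$ is a triangular matrix with entries of the form $\pi(p\cdot f)$, and all its diagonal entries are $\pi(f)$. For $G=\R^n$ it records the Taylor polynomial of $\wh f$ at the point $\pi$.

\subsection{Functional calculus}

The next two lemmas are versions of results of Dixmier \cite{Di1}, Hulanicki \cite{Hu} and Ludwig \cite{Lu}. We give the proofs because the dependence on $b$ in (\ref{poly}) is essential. Functions of self-adjoint elements are taken in $\C1+C^*(G)$, which acts on $L^2(G)$ by left convolution.

\begin{lemma}\label{calc}
Let $z=\gamma1+b$ with $\gamma\in\R$ and $b=b^*\in\S$.
\begin{enumerate}
\item[(a)] Let $\chi\in C_c^\infty(\R)$ and $\theta(t)=(\chi(0)-\chi(t))/t$. There is a constant $C$, depending only on $\chi$ and $m$, such that
\begin{equation}\label{poly}
\|\chi(z)f\|_m+\|\theta(z)f\|_m\le C(1+|b|_m)^m\|f\|_m .
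\end{equation}
\item[(b)] If $\varphi\in C^\infty(\R)$, then $\varphi(z)\in\varphi(\gamma)1+\S$.
\item[(c)] If $r\in\C1+\S$ is invertible in $\C1+C^*(G)$, then $r^{-1}\in\C1+\S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Convolution by $b$ is bounded on $H_m$, so $f_t=e^{itb}f$ is a smooth curve in $H_m$. Since $b$ is self-adjoint and $|w(yx)^m-w(x)^m|\le m\,w(y)^mw(x)^{m-1}$,
\[
\Big|\frac d{dt}\|f_t\|_m^2\Big|\le2\,\|w^m\cdot(bf_t)-b(w^m\cdot f_t)\|_{L^2}\,\|f_t\|_m\le2m|b|_m\|f_t\|_{m-1}\|f_t\|_m .
\]
Induction on $m$ gives $\|f_t\|_m\le(1+|t|\,|b|_m)^m\|f\|_m$. Now write $\chi(t)=\int\wh\chi(r)e^{irt}dr$ and $\theta(t)=-i\int\wh\chi(r)\int_0^re^{ir't}dr'dr$.

(b) On the spectrum of $b$ we have $\varphi(\gamma+t)=\varphi(\gamma)+\varphi'(\gamma)t+t^2\chi(t)$ with $\chi\in C_c^\infty(\R)$. By (a), $\chi(b)b\in\bigcap_mH_m$, and so $b\chi(b)b\in\S$.

(c) Apply (b) to $rr^*$ and use $r^{-1}=r^*(rr^*)^{-1}$.
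\end{proof}

Let $\Lambda\subset\S$ be the set of all $\varphi(b)$, where $b=b^*\in\S$ and $\varphi$ is real, smooth and zero near $0$. For $u\in\Lambda$ there is an $e\in\Lambda$ with $eu=ue=u$.

\begin{lemma}\label{units}
\begin{enumerate}
\item[(a)] Every $f\in\S$ lies in the closure of $\Lambda f$ and in the closure of $f\Lambda$.
\item[(b)] Let $A$ be a two-sided ideal of $\S$. If $u,e\in\S$, $ue=u$ and $\pi(e)=0$ for all $\pi\in h(A)$, then $u\in A$. A closed two-sided ideal with empty hull equals $\S$.
\item[(c)] If $U\subset\wh G$ is open and $\pi_0\in U$, there are $v,e\in\Lambda$ with $ev=v$, $\pi_0(v)\ne0$ and $\pi(e)=0$ for all $\pi\notin U$.
\item[(d)] For $u\in\Lambda$, all the jets $\pi_M(u)$ have finite rank.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Given $q$, choose $m$ as in (\ref{reg}). If $b=b^*\in C_c^\infty(G)$ is non-negative, with integral $1$ and small support, then $q(b^{m+2}f-f)$ is small. Let $\chi\in C_c^\infty(\R)$ be real and equal to $1$ near $0$, and put $u_\delta=b^{m+2}(1-\chi(b/\delta))\in\Lambda$. With $\chi_1(t)=t^{m+1}\chi(t)$, (\ref{poly}) gives
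\[
\|b^{m+2}-u_\delta\|_m=\delta^{m+1}\|\chi_1(b/\delta)b\|_m=O(\delta).
\]
Hence $q(b^{m+2}f-u_\delta f)\to0$. The other assertion follows by taking adjoints.

(b) The closure of $A$ in $C^*(G)$ is the kernel of $h(A)$, so it contains $e$. Choose $a\in A$ with $\|e-a\|_{C^*}<1$. Then $r=1-e+a$ is invertible in $\C1+\S$, and $u=uar^{-1}\in A$. If $h(A)=\emptyset$, this shows $\Lambda\subset A$, and (a) applies.

(c) Take a positive element of $C^*(G)$ which vanishes outside $U$ and has norm $1$ at $\pi_0$. Approximate it by $b=b^*\in\S$ with an error less than $1/4$. Put $v=\varphi(b)$ and $e=\varphi_1(b)$, where $\varphi=0$ on $[-\frac12,\frac12]$, $\varphi=1$ outside $[-\frac34,\frac34]$, $\varphi_1=0$ on $[-\frac14,\frac14]$ and $\varphi_1=1$ outside $[-\frac12,\frac12]$.

(d) Choose $e=\varphi_1(b)\in\Lambda$ with $eu=u$. As $\pi(b)$ is compact, $\pi(e)$ has finite rank. Thus $\pi_M(e)$ is the sum of an operator of finite rank and a strictly triangular one. For $r=\dim\P_M$, the operator $\pi_M(u)=\pi_M(e)^r\pi_M(u)$ therefore has finite rank.
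\end{proof}

\section{The spectral theorem}\label{main}

\begin{theorem}\label{spectral}
Let $G$ be a connected, simply connected nilpotent Lie group, let $I$ be a closed two-sided ideal of $\S(G)$ and let $f\in\S(G)$. The following conditions are equivalent.
\begin{enumerate}
\item[(i)] $f\in I$.
\item[(ii)] $f\in\ol{I+\m_M(\pi)}$ for all $\pi\in\wh G$ and all $M\in\N$.
\item[(iii)] Every generalised coefficient which annihilates $I$ annihilates $f$.
\end{enumerate}
\end{theorem}

The Hahn--Banach theorem turns this into a statement on distributions.

\begin{theorem}\label{synth}
Every weakly closed subspace of $\S'(G)$ which is invariant under left and right translations is the closed linear span of the generalised coefficients it contains.
\end{theorem}

\begin{corollary}
Every closed two-sided ideal of $\S(G)$ is an intersection of closed two-sided ideals whose hull is one point:
\[
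I=\bigcap_{\pi\in h(I)}\ \bigcap_{M\in\N}\ \ol{I+\m_M(\pi)}.
\]
The smallest closed two-sided ideal with a given hull $E$ consists of the functions all of whose jets vanish at every point of $E$.
\end{corollary}

\begin{proof}
The function $v=e^rv$ of Lemma \ref{units}(c) has all its jets zero outside $U$. So for $E$ closed, the ideal $\bigcap_{\pi\in E}\bigcap_M\m_M(\pi)$ has hull $E$, and $\m_M(\pi)$ has hull $\{\pi\}$. If $\pi\notin h(I)$, then $\ol{I+\m_M(\pi)}=\S$ by Lemma \ref{units}(b). Both assertions now follow from Theorem \ref{spectral}.
\end{proof}

For $L^1(G)$ the order of the jets can be bounded.

\begin{theorem}\label{Lone}
There is an integer $M_0$, depending only on $G$, with the following property. Let $J$ be a closed two-sided ideal of $L^1(G)$. A Schwartz function belongs to $J$ if and only if it is annihilated by all generalised coefficients of order at most $M_0$ which annihilate $J\cap\S(G)$.
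\end{theorem}

Thus the closed ideals of $L^1(G)$ in which the Schwartz functions are dense are determined by the $M_0$-jets of these functions. We make no claim about the other closed ideals of $L^1(G)$.

\section{Proof of the spectral theorem}\label{proof}

By a \emph{vector state} of $\pi\in\wh G$ we mean a function $\omega(x)=\langle\pi(x)\xi,\xi\rangle$, where $\xi$ is a smooth unit vector. A convex combination $\omega$ of vector states defines a state of $\C1+C^*(G)$, with $\omega(f)=\int\omega\cdot f$ for $f\in\S$. Fix $k\in C_c^\infty(\g)$ with $0\le k\le1$ and $k=1$ near $0$. For $0<\ep\le1$ put
\[
\delta_\ep x=(\ep^{d_1}x_1,\dots,\ep^{d_n}x_n),\qquad k_\ep=k\circ\delta_\ep,\qquad \psi_{\omega,\ep}=k_\ep\cdot\ol\omega\in C_c^\infty(G).
\]
The maps $\delta_\ep$ need not be automorphisms. Since $k_\ep$ is supported in a ball $\|x\|\le C\ep^{-s}$, for each $m$ there is a $\kappa=\kappa(m)\in\N$ such that
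\begin{equation}\label{size}
|\psi_{\omega,\ep}|_m\le C\ep^{-\kappa},
\end{equation}
uniformly in $\omega$.

\subsection{A Taylor estimate}

\begin{lemma}\label{taylor}
Given $m,N\in\N$, there are $M,m'\in\N$ and $C>0$ such that
\[
\|\psi_{\omega,\ep}\,h\|_m\le C\ep^N|h|_{m'}
\]
for all $\pi\in\wh G$, all vector states $\omega$ of $\pi$, all $h\in\m_M(\pi)$ and all $0<\ep\le1$.
\end{lemma}

\begin{proof}
The product $\mu_\ep(a,b)=\delta_\ep\big((\delta_\ep^{-1}a)(\delta_\ep^{-1}b)\big)$ is a group law on $\g$ in which the inverse of $b$ is $-b$. It is a polynomial map of degree at most $s$. Its coefficients are polynomials in $\ep$, hence bounded for $0<\ep\le1$. Put $\Phi_\ep(a,b)=k(\mu_\ep(a,-b))$. On the support of $\Phi_\ep$ we have $a\in\mu_\ep(\operatorname{supp}k,b)$, so $\|a\|\le C(1+\|b\|)^s$. Consequently, for $j,\ell\in\N$, the derivatives of $\Phi_\ep$ of order $\ell$ in $b$ are bounded by $C(1+\|a\|)^{-j}(1+\|b\|)^{m''}$, with $C$ and $m''$ independent of $\ep$. Let $Q_{\ep,a}$ be the Taylor polynomial of degree $\ell-1$ of $\Phi_\ep(a,\cdot)$ at $0$. Then
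\[
|\Phi_\ep(a,b)-Q_{\ep,a}(b)|\le C(1+\|a\|)^{-j}\|b\|^\ell(1+\|b\|)^{m''}.
\]
If $\omega$ is defined by the vector $\xi$, then
\[
(\psi_{\omega,\ep}\,h)(x)=\int_G\Phi_\ep(\delta_\ep x,\delta_\ep y)\,\langle\pi(y)\pi(x)^{-1}\xi,\xi\rangle\,h(y)\,dy .
\]
The polynomial $y\mapsto Q_{\ep,\delta_\ep x}(\delta_\ep y)$ belongs to $\P_{s\ell}$. If $h\in\m_{s\ell}(\pi)$, it can be subtracted from $\Phi_\ep$ without changing the integral. Since $\|\delta_\ep y\|\le\ep\|y\|$ and $1+\|\delta_\ep x\|\ge\ep^s(1+\|x\|)$, we obtain
\[
|(\psi_{\omega,\ep}\,h)(x)|\le C\ep^{\ell-sj}(1+\|x\|)^{-j}\int_G(1+\|y\|)^{\ell+m''}|h(y)|\,dy .
\]
Choose $j$ such that $(1+\|x\|)^{-j}\in H_m$, and then $\ell=N+sj$ and $M=s\ell$.
\end{proof}

\subsection{A substitute for partitions of unity}

\begin{lemma}\label{partition}
For $e\in\S$ there are $c\in\,]0,\frac14]$ and $\ep_0>0$ with the following property. For every $D\subset\wh G$ and $0<\ep\le\ep_0$ there is a finite sum
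\[
\psi=\sum_jt_j\psi_{\omega_j,\ep},\qquad t_j\ge0,\quad\sum_jt_j\le1,
\]
where $\omega_j$ is a vector state of some $\pi_j\in D$, such that
\[
z=\psi^*\psi+(1-e)^*(1-e)
\]
satisfies $\pi(z)\ge c$ for all $\pi\in\ol D$.
\end{lemma}

\begin{proof}
Choose a compact set $B$ with $\int_{G\setminus B}|e|\le\frac14$, and $\ep_0$ such that $k_\ep=1$ on $B$ for $\ep\le\ep_0$. Put $\gamma=(4+4\|e\|_{L^2})^{-2}$ and $c=\gamma^2/4$.

Let $\Omega$ be the set of those convex combinations $\omega$ of vector states of elements of $D$ for which $\omega((1-e)^*(1-e))\le\frac14$. It is a bounded convex subset of the Hilbert space $L^2(G,k_\ep dx)$. For $\omega\in\Omega$ we have $|1-\omega(e)|\le\frac12$, hence $|\int_B\omega\cdot e|\ge\frac14$, and so $\int|\omega|^2k_\ep\ge\gamma$.

If $\Omega$ is empty, take $\psi=0$. Otherwise let $\omega_*$ be the element of least norm in the closure of $\Omega$. For all $\omega\in\Omega$,
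\[
\operatorname{Re}\int\omega\,\ol{\omega_*}\,k_\ep\ \ge\ \int|\omega_*|^2k_\ep\ \ge\ \gamma .
\]
Choose $\omega'\in\Omega$ so close to $\omega_*$ that $\operatorname{Re}\int\omega\,\ol{\omega'}\,k_\ep\ge\gamma/2$ for all $\omega\in\Omega$, and put $\psi=\psi_{\omega',\ep}$. Then $\omega(\psi^*\psi)\ge|\omega(\psi)|^2\ge c$ for $\omega\in\Omega$.

A vector state $\omega$ of an element of $D$ either lies in $\Omega$ or satisfies $\omega(z)>\frac14$. Thus $\pi(z)\ge c$ for $\pi\in D$. The element $(c-z)_+$ of $C^*(G)$ vanishes on $D$, and therefore on $\ol D$.
\end{proof}

\subsection{From exact jets to the ideal}

\begin{proposition}\label{exact}
For every $m$ there is an $M$, depending only on $m$ and $G$, with the following property. Let $L$ be a left ideal of $\S$. Let $T\in\S'(G)$ vanish on $L$ and satisfy
\begin{equation}\label{order}
|T(ag)|\le C_a\|g\|_m\qquad(a,g\in\S).
\end{equation}
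If $f\in L+\m_M(\pi)$ for every $\pi\in\wh G$, then $T(f)=0$.
\end{proposition}

\begin{proof}
Take $\kappa$ from (\ref{size}). Let $M$ and $m'$ be given by Lemma \ref{taylor} for $N=(2m+1)\kappa+1$. Consider the closed two-sided ideal
\[
A=\{v\in\S;\ T(avgf)=0\text{ for all }a,g\in\S\}.
\]
If $A=\S$, then $T(f)=0$, since $\S$ has an approximate identity. By Lemma \ref{units}(b), it suffices to derive a contradiction from $h(A)\ne\emptyset$.

For each $\pi\in h(A)$ write $f=f_\pi+h_\pi$ with $f_\pi\in L$ and $h_\pi\in\m_M(\pi)$. By Baire's theorem there are $R>0$ and an open set $U\subset\wh G$ such that
\[
\emptyset\ne U\cap h(A)\subset\ol D,\qquad\text{where }D=\{\pi\in h(A);\ |h_\pi|_{m'}\le R\}.
\]
Fix $\pi_0\in U\cap h(A)$ and choose $v,e$ as in Lemma \ref{units}(c). We shall show that $v\in A$, which contradicts $\pi_0(v)\ne0$.

Apply Lemma \ref{partition} to $e$ and $D$. For each small $\ep$ we get $\psi$ and $z$ with $\pi(z)\ge c$ on $\ol D$, where $c$ does not depend on $\ep$. Outside $U$ we have $\pi(e)=0$, so $\pi(z)\ge1$ there. Hence $\pi(z)\ge c$ on the whole of $h(A)$.

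Fix $\chi,\chi_1\in C_c^\infty(]-c,c[)$ with $\chi(0)=1$ and $\chi\chi_1=\chi$, and put $\theta(t)=(1-\chi(t))/t$. As $z\in1+\S$, the elements $\chi(z)$ and $\chi_1(z)$ lie in $\S$. The second vanishes on $h(A)$, so $\chi(z)\in A$ by Lemma \ref{units}(b). We have $1=\chi(z)+\theta(z)z$, and $zv=\psi^*\psi v$ because $(1-e)v=0$. For $g\in\S$ it follows that
\[
vgf=\chi(z)\,vgf+\sum_jt_j\,\theta(z)\psi^*\psi_{\omega_j,\ep}\,vgf_{\pi_j}+r_\ep,
\]
where
\[
r_\ep=\theta(z)\psi^*\sum_jt_j\,\psi_{\omega_j,\ep}\,vgh_{\pi_j}.
\]
Multiply on the left by $a\in\S$ and apply $T$. The first term gives $0$, since $\chi(z)\in A$. The second gives $0$, since it lies in $L$. Thus $T(avgf)=T(ar_\ep)$.

Now $vgh_{\pi_j}\in\m_M(\pi_j)$ and $|vgh_{\pi_j}|_{m'}\le R\,|vg|_{m'}$. By (\ref{size}) we have $|\psi^*|_m\le C\ep^{-\kappa}$ and $|z-1|_m\le C\ep^{-2\kappa}$. So (\ref{poly}) and Lemma \ref{taylor} give
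\[
\|r_\ep\|_m\le C\,\ep^{-2\kappa m}\,\ep^{-\kappa}\,\ep^N=C\ep,
\]
with $C$ independent of $\ep$. Letting $\ep\to0$ in (\ref{order}), we find $T(avgf)=0$. Hence $v\in A$.
\end{proof}

\subsection{Two-sided ideals}

\begin{lemma}\label{finite}
Let $I$ be a two-sided ideal of $\S$, $\pi\in\wh G$ and $M\in\N$. Suppose that $f\in\S$ is annihilated by every generalised coefficient of $\pi$ of order at most $M$ which annihilates $I$. Then $ufu'\in I+\m_M(\pi)$ for all $u,u'\in\Lambda$.
\end{lemma}

\begin{proof}
By Lemma \ref{units}(d), the space $\pi_M(u\S u')$ is finite dimensional. If $\pi_M(ufu')$ is not in the subspace $\pi_M(uIu')$, there is a linear form $\lambda$ which vanishes on this subspace but not at $\pi_M(ufu')$. On a finite dimensional space of operators, every linear form is a finite sum of vector functionals. So
\[
\lambda(\pi_M(ugu'))=\sum_i\langle\pi_M(g)\,\pi_M(u')\xi_i,\ \pi_M(u)^*\eta_i\rangle\qquad(g\in\S).
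\]
The components of $\pi_M(u')\xi_i$ and $\pi_M(u)^*\eta_i$ are smooth vectors of $\pi$. The right hand side is therefore the integral of $g$ against a generalised coefficient of order at most $M$. This coefficient annihilates $I$ but not $f$, which is excluded. Hence $\pi_M(ufu')\in\pi_M(I)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{spectral} and \ref{Lone}]
The implications (i) $\Rightarrow$ (ii) $\Rightarrow$ (iii) are clear. Assume (iii), and let $T\in\S'(G)$ vanish on $I$. By (\ref{reg}), $T$ satisfies (\ref{order}) for some $m$. Lemma \ref{finite} and Proposition \ref{exact} give $T(ufu')=0$ for all $u,u'\in\Lambda$. Then $T(f)=0$ by Lemma \ref{units}(a). Thus $f\in I$ by the Hahn--Banach theorem.

For Theorem \ref{Lone}, apply the same argument to $I=J\cap\S$ and to the functions $T\in L^\infty(G)$ which annihilate $J$. They all satisfy (\ref{order}) for any $m$ such that $w^{-m}\in L^2(G)$. So one value $M=M_0$ serves for all of them.
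\end{proof}

\subsection{Left ideals}

Proposition \ref{exact} holds for left ideals, but the spectral theorem does not.

\begin{proposition}
Let $G$ be the three-dimensional Heisenberg group. There is a proper closed left ideal $L$ of $\S$ such that $L+\m_M(\pi)$ is dense for all $\pi$ and $M$. Its annihilator is a non-zero closed left-invariant subspace of $\S'(G)$ which contains no non-zero generalised coefficient.
\end{proposition}

\begin{proof}
Let $Z$ span the centre of $\g$. For $\lambda>0$ let $\pi^\lambda$ be the Schr\"odinger representation on $L^2(\R)$ with $d\pi^\lambda(Z)=i\lambda$. Let $(\xi_k)_{k\ge0}$ be the Hermite basis, and $\mathfrak s$ the Fr\'echet space of operators with rapidly decreasing matrix in this basis. The operator kernel of $\pi^\lambda(f)$ is a partial Fourier transform of $f$, up to a linear change of variables. Hence $\lambda\mapsto\pi^\lambda(f)$ is a smooth $\mathfrak s$-valued field, every field in $C_c^\infty(]0,\infty[,\mathfrak s)$ is of this form, and $\ker\pi^\lambda\cap\S=(Z-i\lambda)\S$.

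After one integration by parts, we see that the series
\[
\sum_{k\ge0}2^ke^{i2^k\lambda}\,\pi^\lambda(f)\xi_k
\]
converges to an $L^2(\R)$-valued distribution in $\lambda\in\,]1,2[$, which depends continuously on $f$. Let $L$ be the set of $f$ for which this distribution is $0$. Replacing $f$ by $af$ multiplies the distribution by the smooth field $\pi^\lambda(a)$, so $L$ is a closed left ideal. It is proper, as is shown by a field equal to $\langle\cdot,\xi_0\rangle\xi_0$ on $[1,2]$.

Let $d\pi(Z)=i\lambda_0$ and $r=\dim\P_M$. Then $(Z-i\lambda_0)^r\S\subset\m_M(\pi)$. If $\lambda_0\notin[1,2]$, a partition of unity in the central Fourier variable gives $L+(Z-i\lambda_0)^r\S=\S$. Suppose that $\lambda_0\in[1,2]$. Let $F$ be a finite matrix, and let $\eta\in C_c^\infty(]0,\infty[)$ equal $1$ on $[1,2]$. For large $K$, the field
\[
\eta(\lambda)\Big(F-2^{-K}e^{-i2^K\lambda}\,\langle\cdot,\xi_K\rangle\sum_k2^ke^{i2^k\lambda}F\xi_k\Big)
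\]
comes from an element of $L$. Its value at $\lambda_0$ tends to $F$ in $\mathfrak s$ as $K\to\infty$. By the open mapping theorem, $L+(Z-i\lambda_0)\S$ is dense in $\S$. Since $ZL\subset L$, iteration shows that $L+(Z-i\lambda_0)^r\S$ is dense as well.
\end{proof}

\section{Division in $\S(G)$}\label{div}

We regard $\U=U(\g_\C)$ as the algebra of distributions supported at the identity. It acts on $\S$ by left convolution, and ${}^tu$ denotes the transpose of $f\mapsto uf$. If $u_1,\dots,u_r$ generate a two-sided ideal $P$ of $\U$ as a right ideal, then $P\S=u_1\S+\dots+u_r\S$.

\begin{theorem}\label{division}
Let $P$ be a two-sided ideal of $\U$. Then $P\S$ is a closed two-sided ideal of $\S$, and $\operatorname{Tor}_i^{\U}(\U/P,\S)=0$ for all $i\ge1$. A Schwartz function belongs to $P\S$ if and only if it is annihilated by all generalised coefficients $\phi$ such that ${}^tu\,\phi=0$ for every $u\in P$.
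\end{theorem}

\begin{corollary}\label{solve}
Let $u_1,\dots,u_r$ be as above and $T_1,\dots,T_r\in\S'(G)$. The system ${}^tu_iT=T_i$, $1\le i\le r$, has a solution $T\in\S'(G)$ if and only if
\[
\sum_i{}^tv_iT_i=0\quad\text{whenever }v_i\in\U\text{ and }\sum_iu_iv_i=0 .
\]
The solutions of the homogeneous system are the closed span of the generalised coefficients which solve it. In particular, every non-zero bi-invariant differential operator on $G$ maps $\S'(G)$ onto $\S'(G)$.
\end{corollary}

Invariance on one side is not enough: Lewy's operator on the Heisenberg group is not even locally solvable.

Our only analytic input is the commutative theorem of Malgrange. The induction lets the Lie algebra depend on parameters, as in the method of variable groups of \cite{LZ,LLM}, but here the parameters run through arbitrary real affine schemes. The passage to formal completions is the usual device of the commutative theory; see also \cite{AGKL} for its use in Lie algebra homology.

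\subsection{Regular modules}

Let $R$ be a Noetherian $\C$-algebra and $E$ a Fr\'echet space on which $R$ acts from the left by continuous operators.

\begin{definition}
A complex $\cdots\to K_1\stackrel d\to K_0\to0$ of Fr\'echet spaces is \emph{regular} if $H_i(K)=0$ for $i\ge1$ and $dK_1$ is closed. A finitely generated right $R$-module $Q$ is \emph{$E$-regular} if $L_\bullet\otimes_RE$ is regular, where $L_\bullet$ is a resolution of $Q$ by finitely generated free modules.
\end{definition}

This means that $\operatorname{Tor}_i^R(Q,E)=0$ for $i\ge1$ and that $Q\otimes_RE$ is Hausdorff. It does not depend on the resolution. We shall use the usual change of rings. If $J$ is a two-sided ideal and $R/J$ is $E$-regular, then $\operatorname{Tor}^R_i(Q,E)=\operatorname{Tor}^{R/J}_i(Q,E/JE)$ for every $R/J$-module $Q$. So $Q$ is $E$-regular over $R$ if and only if it is $E/JE$-regular over $R/J$.

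\begin{lemma}\label{three}
Let $0\to K'\to K\to K''\to0$ be an exact sequence of complexes of Fr\'echet spaces, with continuous maps, and let $K''$ be regular. Then $K$ is regular if and only if $K'$ is. In particular, an extension of two $E$-regular modules is $E$-regular.
\end{lemma}

\begin{proof}
The long exact sequence gives $H_i(K')=H_i(K)$ for $i\ge1$, and $dK_1'=K_0'\cap dK_1$. So $dK_1'$ is closed if $dK_1$ is. Conversely, $W=dK_1+K_0'$ is closed, being the inverse image of $dK_1''$. The surjection $K_1\oplus K_0'\to W$ is therefore open. The inverse image of $dK_1$ under it is $K_1\oplus dK_1'$. So $dK_1$ is closed if $dK_1'$ is. The last assertion follows from the horseshoe lemma.
\end{proof}

For a central element $c\in R$ put $E^\flat=\bigcap_Nc^NE$ and $\wh E=\varprojlim E/c^NE$. We call $c$ \emph{admissible} for $E$ if it is injective with closed range on $E$, and $E\to\wh E$ is surjective. Then $E^\flat$ and $\wh E$ are Fr\'echet modules, and $c$ is invertible on $E^\flat$.

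\begin{lemma}\label{glue}
Let $c$ be admissible for $E$ and injective on $Q$. Suppose that all the modules $Q/c^NQ$ are $E$-regular. Then $Q$ is $E$-regular if and only if it is $E^\flat$-regular. In that case $c$ is admissible for $Q\otimes_RE$, and $(Q\otimes_RE)^\flat=Q\otimes_RE^\flat$.
\end{lemma}

\begin{proof}
Let $L_\bullet$ resolve $Q$ and put $K=L_\bullet\otimes_RE$. The cone of $c^N$ on $L_\bullet$ resolves $Q/c^NQ$. Hence the cone of $c^N$ on $K$ is regular. As $c$ is injective on $E$, this means that $K/c^NK$ is regular.

The complexes $K/c^NK$ form an inverse system with surjective maps, and their homology vanishes in positive degrees. By the Milnor exact sequence, the limit $\wh K=L_\bullet\otimes_R\wh E$ has no homology in positive degrees, and $H_0(\wh K)=\varprojlim H_0(K/c^NK)$. This space is Hausdorff, so $\wh K$ is regular. Now apply Lemma \ref{three} to
\[
0\to L_\bullet\otimes_RE^\flat\to K\to\wh K\to0 .
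\]
Suppose that $Q$ is $E$-regular and put $E_Q=Q\otimes_RE$. The regularity of $Q/cQ$ shows that $c$ is injective with closed range on $E_Q$. In degree $0$, the homology sequence reads $0\to Q\otimes_RE^\flat\to E_Q\to\wh{E_Q}\to0$. This gives the remaining assertions.
\end{proof}

\subsection{Spaces of parameters}

Malgrange \cite{Ma} proved that $\S'(\R^d)$ is an injective module over the ring of polynomials, acting by multiplication. By the closed range theorem, this is equivalent to the following statement.

\medskip
\noindent(M)\quad\emph{Every finitely generated $\C[y_1,\dots,y_d]$-module is $\S(\R^d)$-regular.}
\medskip

Let $(\beta,x)\in\R^\nu\times\R^n$. For a real polynomial $\Delta(\beta)\ne0$ put
\[
\S_\Delta=\bigcap_N\Delta^N\cdot\S(\R^\nu\times\R^n).
\]
This space consists of the smooth functions on $\{\Delta\ne0\}$ all of whose derivatives are $O(|\Delta|^N(1+\|\beta\|+\|x\|)^{-N})$ for every $N$, extended by zero.

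\begin{lemma}\label{comm}
Every finitely generated $\C[\beta,1/\Delta]$-module is $\S_\Delta$-regular. Every real polynomial $c(\beta)\ne0$ is admissible for $\S_\Delta$, and $\S_\Delta^\flat=\S_{c\Delta}$.
\end{lemma}

\begin{proof}
For $\Delta=1$ the first assertion follows from (M), since $\C[\beta,x]$ is free over $\C[\beta]$.

Suppose that the first assertion holds for some $\Delta$, and put $E=\S_\Delta$. Applied to the quotient by $c$, it shows that $c$ is injective with closed range on $E$. To lift a formal series $\sum c^Nf_N\in\wh E$ we use Borel's construction. Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$. As $\delta\to0$, the function $c^N\chi(c/\delta)f_N$ tends to $0$ in every Schwartz semi-norm which involves fewer than $N$ derivatives. So $\sum c^N\chi(c/\delta_N)f_N$ converges in $E$ for suitable $\delta_N$. Its sum is a lift, because $(1-\chi(c/\delta_N))f_N\in E^\flat$ and the spaces $c^NE$ are closed. Thus $c$ is admissible, and clearly $E^\flat=\S_{c\Delta}$.

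It remains to prove the first assertion for general $\Delta$. Apply Lemma \ref{glue} to $E=\S_1$ and $c=\Delta$. It shows that every finitely generated $\C[\beta]$-module without $\Delta$-torsion is $\S_\Delta$-regular. Every finitely generated $\C[\beta,1/\Delta]$-module is the localisation of such a module.
\end{proof}

A \emph{base} is a real algebra given in the form $\O=\R[\beta,1/\Delta]/\mathfrak a$. We attach to it the space $E_n(\O)=\S_\Delta/\mathfrak a\S_\Delta$. Quotients of $\O$, localisations $\O[1/c]$ and the polynomial ring $\O[t]$ are bases in the obvious way. We record three properties.

\begin{enumerate}
\item[(B1)] $E_n(\O)$ is a Fr\'echet space, and every finitely generated $\O_\C$-module is $E_n(\O)$-regular. This follows from Lemma \ref{comm} by change of rings.
\item[(B2)] A non-zero-divisor $c\in\O$ is admissible for $E_n(\O)$, and $E_n(\O)^\flat=E_n(\O[1/c])$. Indeed, up to a unit $c$ is the class of a polynomial, and Lemma \ref{glue} applies to $E=\S_\Delta$ and $Q=\O_\C$.
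\item[(B3)] Differential operators in $x$ with coefficients in $\O_\C[x]$ act on $E_n(\O)$. Multiplication by $e^{i\varphi}$, with $\varphi\in\O[x]$, and the substitution $x_j\mapsto x_j+q(x_1,\dots,x_{j-1})$, with $q\in\O[x]$, give automorphisms of $E_n(\O)$ which transform these operators by the usual formulas. To see this, lift the coefficients to $\R[\beta,1/\Delta]$ and use the description of $\S_\Delta$ above. Finally $E_n(\O)=E_{n-1}(\O[t])$, where $t$ is one of the coordinates $x_j$ or its Fourier dual variable.
\end{enumerate}

\subsection{Variable enveloping algebras}

\begin{definition}
A \emph{frame} of dimension $n$ over a base $\O$ is a family of operators
\[
X_j=\partial_j+\sum_{l>j}a_{jl}\,\partial_l+ib_j,\qquad a_{jl}\in\O[x_1,\dots,x_{l-1}],\quad b_j\in\O[x],\quad1\le j\le n,
\]
such that
\[
[X_j,X_l]\in\sum_{r>\max(j,l)}\O X_r+i\O .
\]
The \emph{algebra of the frame} is the subalgebra $R$ of the Weyl algebra over $\O_\C$ generated by $\O_\C$ and the $X_j$.
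\end{definition}

By the commutation relations and the triangular form of the symbols, the ordered monomials in the $X_j$ form a basis of $R$ over $\O_\C$. The associated graded ring is a polynomial ring over $\O_\C$, so $R$ is Noetherian. Passing to a quotient or a localisation of $\O$ has the same effect on $R$.

\begin{proposition}\label{frames}
Let $R$ be the algebra of a frame of dimension $n$ over $\O$, and let $P$ be a two-sided ideal of $R$. Then $R/P$ is $E_n(\O)$-regular.
\end{proposition}

\begin{proof}
We use induction on $n$, for all bases at once. The case $n=0$ is (B1). Let $n\ge1$ and $E=E_n(\O)$. Suppose that the assertion fails, and let $P$ be maximal among the two-sided ideals for which $R/P$ is not $E$-regular.

\medskip\noindent\emph{Reducing the base.}
Put $\mathfrak b=P\cap\O$. Since $R$ is free over $\O_\C$, (B1) shows that $R/\mathfrak bR$ is $E$-regular. By change of rings we may replace $\O$ by $\O/\mathfrak b$, and so assume that $P\cap\O=0$.

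Let $0\ne c\in\O$ and $P'=\{r\in R;\ cr\in P\}$. There is an exact sequence
\[
0\to R/P'\stackrel c\to R/P\to R/(P+cR)\to0 .
\]
If $P'\ne P$, both outer terms are $E$-regular by the maximality of $P$, which contradicts Lemma \ref{three}. So $c$ is injective on $R/P$, and hence on $\O$. Moreover $c^N\notin P$, so the modules $R/(P+c^NR)$ are $E$-regular. By (B2) and Lemma \ref{glue}, the assertion also fails for the ideal $P[1/c]$ over the base $\O[1/c]$. We are thus free to invert one non-zero element of $\O$. The maximality of $P$ will not be used again.

\medskip\noindent\emph{Reducing the dimension.}
After conjugation by $e^{i\varphi}$, where $\partial_n\varphi=b_n$, we have $X_n=\partial_n$. Write $[X_n,X_l]=i\omega_l$ with $\omega_l\in\O$.

\medskip\noindent\emph{Case 1: all $\omega_l$ vanish.}
Then no coefficient of the frame depends on $x_n$. The Fourier transform in $x_n$ turns $X_n$ into $it$, and $X_1,\dots,X_{n-1}$ into a frame of dimension $n-1$ over $\O[t]$. Its algebra is $R$, and $E=E_{n-1}(\O[t])$. So $R/P$ is $E$-regular by induction, a contradiction.

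\medskip\noindent\emph{Case 2: some $\omega_l$ is not zero.}
Let $j$ be the largest index with $\omega_j\ne0$. We invert $\omega_j$ and put
\[
\gamma_l=\omega_l/\omega_j,\qquad Y_l=X_l-\gamma_lX_j\quad(l\ne j).
\]
The $Y_l$ commute with $X_n$, and $Y_l\in\sum_{r\ge l}\O X_r$. By the Jacobi identity, $X_n$ commutes with every $[X_l,X_{l'}]$. Therefore
\begin{equation}\label{comY}
[X_l,X_{l'}]\in\sum_{r>\max(l,l'),\ r\ne j}\O Y_r+i\O,
\end{equation}
and the same holds for $[Y_l,Y_{l'}]$.

Let $V_l$ be the vector field part of $X_l$. The $V_l$ form a basis of the $\O[x]$-module of vector fields, so there is a polynomial $1$-form $\eta$ with $\eta(V_l)=\gamma_l$. By (\ref{comY}) we have $\eta([V_l,V_{l'}])=0$, so $\eta$ is closed. Hence $\eta=dt$ for some $t\in\O[x]$. Since $\gamma_j=1$ and $\gamma_l=0$ for $l>j$,
\[
t=x_j+q(x_1,\dots,x_{j-1}).
\]
Take $t$ as a new coordinate in place of $x_j$. The $Y_l$ commute with $t$, and they keep their triangular form in the other coordinates. So they form a frame of dimension $n-1$ over $\O[t]$, and $E=E_{n-1}(\O[t])$. The algebra of this frame is the polynomial ring $R_1[t]$, where $R_1$ is the subalgebra of $R$ generated by $\O_\C$ and the $Y_l$.

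We have $R=\bigoplus_{p\ge0}R_1X_j^p$ and
\[
\Big[X_n,\sum_pr_pX_j^p\Big]=i\omega_j\sum_pp\,r_pX_j^{p-1}\qquad(r_p\in R_1).
\]
Since $P$ is two-sided and $\omega_j$ is invertible, the coefficients $r_p$ of any element of $P$ lie in $P_1=P\cap R_1$. Thus $P=P_1R$.

Let $L_\bullet$ be a resolution of $R_1/P_1$ by finitely generated free right $R_1$-modules. Both $R$ and $R_1[t]$ are free left $R_1$-modules. So $L_\bullet\otimes_{R_1}R$ resolves $R/P$, and $L_\bullet\otimes_{R_1}R_1[t]$ resolves $R_1[t]/P_1[t]$. Tensoring either resolution with $E$ gives the same complex $L_\bullet\otimes_{R_1}E$. It is regular by the induction hypothesis for $R_1[t]$. So $R/P$ is $E$-regular, which is again a contradiction.
\end{proof}

\subsection{Proof of the division theorem}

\begin{proof}[Proof of Theorem \ref{division}]
In exponential coordinates, the right-invariant vector fields attached to a Jordan--H\"older basis of $\g$ form a frame over $\O=\R$, with $b_j=0$. Its algebra is $\U$, acting on $E_n(\R)=\S$. By Proposition \ref{frames}, $P\S$ is closed and the higher Tor groups vanish. The space $P\S$ is invariant under right translations. It is also invariant under left translations, because $P$ is $\operatorname{Ad}(G)$-invariant. So it is a closed two-sided ideal, and Theorem \ref{spectral} gives the last assertion.
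\end{proof}

\begin{proof}[Proof of Corollary \ref{solve}]
The compatibility conditions are clearly necessary. Assume that they hold. The vanishing of $\operatorname{Tor}_1$ says that every relation $\sum_iu_if_i=0$ in $\S$ is a finite sum of relations $(v_1g,\dots,v_rg)$, with $g\in\S$ and $\sum_iu_iv_i=0$. Hence
\[
T\Big(\sum_iu_if_i\Big)=\sum_iT_i(f_i)
\]
defines a linear form on $P\S$. Since $P\S$ is closed, this form is continuous by the open mapping theorem. Any continuous extension of it to $\S$ solves the system. The solutions of the homogeneous system form the annihilator of $P\S$, to which Theorem \ref{synth} applies.

Finally, a non-zero bi-invariant operator is ${}^tu$ for a central element $u\ne0$ of $\U$. The ideal $u\,\U$ is two-sided. There is no compatibility condition, because $\U$ has no zero divisors.
\end{proof}

\end{document}
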